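# G-finite structures without the small index property

Claude

*Autonomous unpublished manuscript*

**Abstract.** An ℵ₀-categorical structure is G-finite if no open subgroup of its automorphism group has an infinite profinite quotient. We show that this does not imply the small index property. There is a G-finite, dependent (NIP), ℵ₀-categorical structure whose automorphism group has no proper open subgroup of finite index, yet has $2^{2^{\aleph_0}}$ subgroups of index two. There are also two G-finite dependent ℵ₀-categorical structures which have isomorphic automorphism groups and are not bi-interpretable. Without G-finiteness, the small index property fails already for stable ℵ₀-categorical structures.

## Annotated Content

**§0 Introduction**

**§1 Covers of coloured trees**

[For each $n$ we find a dependent ℵ₀-categorical structure whose automorphism group has no proper open subgroup of finite index, and has a central involution which is not a product of $n/2$ or fewer squares.]

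**§2 From many sorts to one**

[We interpret a many-sorted ℵ₀-categorical structure in a one-sorted one, so that all automorphisms lift and no finite continuous quotients are added.]

**§3 Preserving stability and dependence**

[The construction of §2 preserves both.]

**§4 The examples**

[We prove the theorems and discuss what remains open.]

## §0 Introduction

Let $M$ be countable and ℵ₀-categorical. The topological group $\operatorname{Aut}(M)$ determines $M$ up to bi-interpretability [AZ86]. We say $M$ has the *small index property* if every subgroup of $\operatorname{Aut}(M)$ of index $<2^{\aleph_0}$ is open. In that case the abstract group already determines the topology. The property holds for the pure set [DNT86], for $(\mathbb Q,<)$ [Tr89], and for the random graph and all ℵ₀-stable ℵ₀-categorical structures [HHLS93].

It fails in an example of Cherlin and Hrushovski (see [La82]), where $\operatorname{Aut}(M)$ maps continuously onto $(\mathbb Z/2)^\omega$. Evans and Hewitt [EH90] used a more elaborate profinite quotient to show that the abstract group need not determine $M$; see also [BEKP18]. All the earlier counterexamples we know of come from infinite profinite quotients.

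Such quotients are excluded by the following condition, which comes from Lascar's work [La82], [La91]. Call $M$ **G-finite** if, in every open subgroup $U$ of $\operatorname{Aut}(M)$, the intersection of the open subgroups of finite index has finite index. The problem is whether profinite quotients are the only obstruction. Does a G-finite structure have the small index property? Can two G-finite structures at least be told apart by their abstract groups? Both answers are negative, even for dependent theories.

**0.1 Theorem.** *There is a countable, one-sorted, ℵ₀-categorical, dependent, G-finite structure $M$ such that $\operatorname{Aut}(M)$ has no proper open subgroup of finite index and has $2^{2^{\aleph_0}}$ subgroups of index $2$.*

**0.2 Theorem.** *There are countable, one-sorted, ℵ₀-categorical, dependent, G-finite structures $M_1,M_2$ whose automorphism groups are isomorphic as groups but not as topological groups. In particular they are not bi-interpretable.*

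As a by-product, the theorem of [HHLS93] does not extend from ℵ₀-stable to stable structures (4.3).

A caution on terminology is needed. We use "G-finite" in the group-theoretic sense above. The version in terms of Lascar strong types also requires G-compactness. Our examples are not G-compact, and we do not settle the question for that narrower class; see 4.4 and 4.5.

We obtain the subgroups of index 2 from a product of groups in which the number of squares needed to write an element is unbounded. This device is familiar for products of finite groups [SW97]. Here the factors must have no finite continuous quotients at all. We arrange this with a quasi-homomorphism into $\mathbb F_2^n$ whose defect has Hamming weight at most 1.

The trees we use, and the cocycle for $n=1$, belong to Cameron's study of treelike objects and two-graphs [Ca87]. Putting together covers of unbounded diameter is the idea of Ziegler's non-G-compact theory [CLPZ01], which Ivanov made ℵ₀-categorical [Iv10]. Sections 2 and 3 adapt Hrushovski's stable ℵ₀-categorical construction [Hr88] (see [Wa94], and [He95] for infinitely many relations) by letting the edges carry labels from another structure. We include the proofs needed for this adaptation.

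**Notation.** $G_A$ is the pointwise stabilizer of $A$ in $G$. We use freely that a continuous surjective homomorphism of Polish groups is open.

**0.3 Definition.** A topological group is *f-connected* if it has no proper open subgroup of finite index. It is *locally f-connected* if its f-connected open subgroups form a base at the identity.

**0.4 Observation.**

1) Let $\pi:G\to H$ be a continuous open surjective homomorphism. If $G$ is f-connected, so is $H$. If $H$ and $\ker\pi$ are f-connected, so is $G$.

2) A product of f-connected groups is f-connected.

3) If $M$ is ℵ₀-categorical and $\operatorname{Aut}(M)$ is locally f-connected, then $M$ is G-finite.

*Proof.* An open subgroup of finite index contains every f-connected subgroup. This gives the second assertion of (1), and the first is clear. It also gives (2), since the factors generate a dense subgroup.

For (3), let $U$ be an open subgroup and let $W\le U$ be open and f-connected. Every open subgroup of finite index in $U$ contains $W$. By ℵ₀-categoricity $W$ has finitely many double cosets, so only finitely many subgroups contain it. $\square_{0.4}$

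## §1 Covers of coloured trees

**1.1 Context.** Fix $n\ge1$. Let $V=\mathbb F_2^n$, let $\|v\|$ be the number of non-zero coordinates of $v$, and let $D=\{v\in V:\|v\|\le1\}$.

**1.2 Definition.** A *coloured tree* is a finite tree in which every vertex other than a leaf has degree 3 and has a colour from $D$. On its set of leaves we put:

(a) the relation $R(x,y;x',y')$, saying that the path from $x$ to $y$ is disjoint from the path from $x'$ to $y'$;

(b) the function $c(x,y,w)\in D$, regarded as finitely many ternary relations. It is the colour of the median of $x,y,w$ when these are distinct, and is $0$ otherwise.

The structure on the leaves determines the coloured tree. Any set of leaves spans a coloured tree, after vertices of degree 2 are suppressed.

A one-point extension of a structure with at least two points is given by an edge, at which the new leaf branches off, and a colour. Two such extensions can be made together, in either order if they use the same edge. Hence these structures form an amalgamation class. Let $X=X_n$ be its Fraïssé limit. It is ℵ₀-categorical, eliminates quantifiers, and has a 2-transitive automorphism group.

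**1.3 Claim.**

1) $X$ is dependent.

2) For all $x,y,w,t\in X$,
$$c(x,y,w)+c(x,y,t)+c(x,w,t)+c(y,w,t)=0.$$

3) $\operatorname{Aut}(X)_B$ is f-connected for every finite non-empty $B\subseteq X$.

*Proof.* 1) Over $m\ge2$ points there are $m+(2m-3)(n+1)$ complete 1-types. This is linear in $m$, so no formula $\varphi(x;\bar y)$ with $x$ a single variable has the independence property. That suffices.

2) If two of the points coincide, two terms vanish and the other two are equal. Four distinct leaves span a tree with two branching vertices, and each is the median of exactly two of the four triples.

3) We first show:

$(*)$ an $\operatorname{Aut}(X)_B$-invariant equivalence relation with finitely many classes, on an orbit $O\subseteq X$ of $\operatorname{Aut}(X)_B$, has only one class.

[Why? We may assume $O\cap B=\emptyset$. Let $a_1,\dots,a_r$ represent the classes. It suffices to find $a\in O$ such that $\operatorname{tp}(aa_i/B)$ does not depend on $i$.

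If $|B|\ge2$, all members of $O$ branch off one edge of the tree spanned by $B$, with one colour. Let $a$ branch off with this colour, nearer to a chosen end of the edge than every $a_i$. If $B=\{b\}$, take the tree spanned by $b,a_1,\dots,a_r$, and let $a$ branch off its edge at $b$ with colour $0$.]

Now let $U\le\operatorname{Aut}(X)_B$ be open of finite index. It contains $\operatorname{Aut}(X)_{Ba_1\dots a_k}$ for some $a_1,\dots,a_k$. If $k>0$, put $B'=B\cup\{a_1,\dots,a_{k-1}\}$. The cosets of $U\cap\operatorname{Aut}(X)_{B'}$ define an invariant equivalence relation with finitely many classes on the orbit of $a_k$ over $B'$. By $(*)$ for $B'$, we get $U\supseteq\operatorname{Aut}(X)_{B'}$. Repeat until $k=0$. $\square_{1.3}$

**1.4 Definition.** Fix $o\in X$. Let $Y=Y_n$ have universe $X\times V$, with projection $p:Y\to X$. Its structure consists of:

(a) the translations $(x,u)\mapsto(x,u+v)$, one function symbol for each $v\in V$;

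(b) the pull-back of $R$;

(c) the symmetric function
$$d\big((x,u),(y,v)\big)=u+v+c(o,x,y),$$
regarded as finitely many binary relations.

The point $o$ is not named. Put $H_n=\operatorname{Aut}(Y_n)$.

As $Y$ is interpretable in $(X,o)$, it is ℵ₀-categorical and dependent. By 1.3(2),
$$d(a,b)+d(b,e)+d(a,e)=c(pa,pb,pe)\in D\qquad(a,b,e\in Y).\tag{$\circledast$}$$
So each member of $H_n$ induces an automorphism of $X$. The translations belong to $H_n$ and are central in it.

**1.5 Claim.** $(H_n)_B$ is f-connected for every finite $B\subseteq Y$, including $B=\emptyset$.

*Proof.* Every $g\in\operatorname{Aut}(X)$ lifts to $Y$, by
$$(x,u)\mapsto\big(gx,\;u+c(o,go,gx)\big).$$
This map preserves $d$ because
$$c(o,go,gx)+c(o,go,gy)+c(o,gx,gy)=c(go,gx,gy)=c(o,x,y).$$
If $g$ fixes $pa$, then composing with a translation gives a lift fixing $a$. Moreover:

$\boxtimes$ for $a\in Y$, the map $b\mapsto(pb,d(a,b))$ is a bijection $Y\to X\times V$. In these coordinates, an element of $(H_n)_a$ which induces $g$ acts as $(g,\mathrm{id})$.

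Hence for $B\neq\empty$ the group $(H_n)_B$ is topologically isomorphic to $\operatorname{Aut}(X)_{pB}$, and 1.3(3) applies.

Let $U\le H_n$ be open of finite index. By the above, it contains every point stabilizer. So it suffices to show that $U$ is transitive on $Y$.

Let $a\in Y$, $x=pa$, $x'\ne x$ and $v\in D$. Choose $b,b'$ outside the fibres over $x$ and $x'$ such that $c(x,x',pb)=v$ and $c(x,x',pb')=0$. By 2-transitivity, some element of $(H_n)_b$ takes $a$ to a point $a'$ over $x'$. Some element of $(H_n)_{b'}$ then takes $a'$ to a point $a''$ over $x$.

Since $d(b,a)=d(b,a')$, equation $(\circledast)$ gives $d(a,a')=v$. In the same way $d(a',a'')=0$. Thus $a''$ is the translate of $a$ by $v$. So each $U$-orbit meets every fibre and is closed under translation by $D$, which generates $V$. $\square_{1.5}$

**1.6 Claim.** Let $z_n\in H_n$ be translation by $(1,\dots,1)$. If $z_n$ is a product of $k$ squares in $H_n$, then $n\le 2k-1$.

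*Proof.* Fix $a\in Y$ and put $q(g)=d(a,ga)$. We have $d(ga,gha)=q(h)$. So $(\circledast)$, applied to $a,ga,gha$, gives
$$\|q(gh)+q(g)+q(h)\|\le1 .$$
Taking $g=h$ gives $\|q(g^2)\|\le1$. By induction, $\|q(g_1^2\cdots g_k^2)\|\le2k-1$. But $q(z_n)=(1,\dots,1)$. $\square_{1.6}$

**1.7 Conclusion.** Let $P=\prod_{n\ge1}H_n$ and $z=(z_n)_{n\ge1}$. Let $P^2$ be the subgroup generated by the squares, without taking closure. Then:

(a) $P$ is f-connected and locally f-connected;

(b) $z$ is a central involution, and $z\notin P^2$;

(c) $P/P^2$ is an $\mathbb F_2$-vector space of dimension $2^{\aleph_0}$.

*Proof.* Clause (a) follows from 1.5 and 0.4(2).

For a set $I$ of positive integers, let $z_I$ have coordinate $z_n$ for $n\in I$ and $1$ elsewhere. The map $I\mapsto z_IP^2$ is linear with respect to symmetric difference. Each element of $P^2$ is a product of finitely many squares, so by 1.6 the kernel contains only finite sets. As $|P|=2^{\aleph_0}$, clauses (b) and (c) follow. $\square_{1.7}$

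The group $P$ is the automorphism group of a structure with infinitely many sorts. We next pass to one sort, keeping 1.7(a) and dependence.

## §2 From many sorts to one

**2.1 Context.** $N$ is a countable structure in a countable language, with non-empty sorts $S_1,S_2,\dots$. The group $\operatorname{Aut}(N)$ has finitely many orbits on each finite product of sorts.

For $\alpha\in(\frac12,1)$ and $s\geq 1$ put
$$\varepsilon_\alpha(s)=\min\Big\{\frac{i-j\alpha}{i}\;:\;i,j\in\mathbb Z,\ 1\le i\le s,\ j\ge0,\ i-j\alpha>0\Big\}.$$
This is positive and non-increasing in $s$, and $\varepsilon_\alpha(1)=1-\alpha$.

**2.2 Claim (Hrushovski).** For some irrational $\alpha\in(\frac12,1)$ we have $\sum_s\varepsilon_\alpha(s)=\infty$.

*Proof.* By Baire's theorem, it is enough to show that for each $L$ the sum exceeds $L$ on a dense open set.

Given a rational $u/v\in(\frac12,1)$, choose $S$ with $\sum_{s\le S}1/(2vs)>L$. Suppose $0<\alpha-u/v<1/(4vS)$. If $i\le S$ and $i-j\alpha>0$, then $j<2S$ and $i-ju/v\ge1/v$, so $i-j\alpha\ge1/(2v)$. Thus $\varepsilon_\alpha(s)\ge1/(2vs)$ for all $s\le S$. $\square_{2.2}$

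Fix such an $\alpha$, and put $f(m)=\sum_{s=1}^m\varepsilon_\alpha(s)$. Then $f(m)\to\infty$.

**2.3 Definition.**

1) A *hypergraph* is a set together with a family of finite subsets of size at least 2, called edges. Each edge $E$ has a label $\ell(E)\in S_{|E|-1}$. Subsets carry the induced structure, and $\ell(A)$ denotes the set of labels of the edges inside $A$. Embeddings are induced and preserve labels.

2) For finite $A$, let $\delta(A)=|A|-\alpha\cdot(\text{number of edges inside }A)$.

3) A subset $A$ of a hypergraph $Z$ is *closed*, written $A\le Z$, if $\delta(W\cap A)\le\delta(W)$ for every finite $W\subseteq Z$.

4) $B\cup C$ is a *free amalgam* over $A$ if $B\cap C=A$ and each edge of $B\cup C$ lies inside $B$ or inside $C$.

5) $\mathcal K$ is the class of finite hypergraphs in which every subset $W$ satisfies $\delta(W)\ge f(|W|)$.

The function $\delta$ is submodular. So $A\le Z$ holds iff $\delta(A_0\cup F)\ge\delta(A_0)$ for all finite $A_0\subseteq A$ and $F\subseteq Z\setminus A$. If $A$ is finite, only $A_0=A$ need be checked. The relation $\le$ is transitive, and closed sets are preserved under intersections and directed unions.

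In a free amalgam, for $A\subseteq C'\subseteq C$ and finite $W\subseteq B\cup C$,
$$\delta(W)-\delta\big(W\cap(B\cup C')\big)=\delta(W\cap C)-\delta(W\cap C').$$
Consequently:

$\boxdot$ if $B\cup C$ is a free amalgam over $A$ and $A\subseteq C'\le C$, then $B\cup C'\le B\cup C$.

A hypergraph consisting of one edge of size $m$ lies in $\mathcal K$, since $f(m)\le m(1-\alpha)\le m-\alpha$.

**2.4 Claim.** If $B,C\in\mathcal K$, $A\le B$ and $A\le C$, then the free amalgam of $B$ and $C$ over $A$ is in $\mathcal K$.

*Proof.* Let $W\subseteq B\cup C$. By symmetry assume $m=|W\cap B|\ge|W\cap C|$. Put $i=|W\setminus B|\le m$. We may assume $i>0$.

By $\boxdot$, $\delta(W)-\delta(W\cap B)=i-j\alpha\ge0$ for some $j\geq0$. This number is non-zero because $\alpha$ is irrational. Hence
$$\delta(W)\ge f(m)+i\,\varepsilon_\alpha(i)\ge f(m+i).\qquad\square_{2.4}$$

The class $\mathcal K$ has countably many isomorphism types. So Fraïssé's construction gives a countable hypergraph $M$ with the following properties:

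(i) $M$ is the union of a chain of finite closed subsets belonging to $\mathcal K$;

(ii) if $A\le M$ and $A\le B\in\mathcal K$, then $B$ embeds over $A$ as a closed subset of $M$.

In particular, every element of $N$ occurs as a label.

Let $A\subseteq M$ be finite. Its finite supersets $W$ with $\delta(W)\le\delta(A)$ satisfy $f(|W|)\le|A|$. So their size is bounded in terms of $|A|$, and one of them, which we call $\operatorname{cl}(A)$, minimizes $\delta$. It is closed.

It is also the least closed superset of $A$. Indeed, if $A\subseteq C\le M$, then $\delta(\operatorname{cl}(A)\cap C)=\delta(\operatorname{cl}(A))$ by minimality. The two sets then have the same size, since $\alpha$ is irrational.

**2.5 Definition.** A bijection $g$ between subsets of $M$ is *compatible* with $h\in\operatorname{Aut}(N)$ if it preserves edges and non-edges, and $\ell(gE)=h\ell(E)$ for every edge $E$ in its domain.

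Let $\Gamma$ be the group of permutations of $M$ which are compatible with some $h$. For $g\in\Gamma$ this $h$ is unique, and we call it $\pi(g)$. Let $M[N]$ be the one-sorted structure on $M$ with a predicate for each $\Gamma$-orbit of finite tuples.

**2.6 Claim.**

1) A bijection between finite closed sets which is compatible with $h$ extends to some $g\in\Gamma$ with $\pi(g)=h$.

2) $M[N]$ is ℵ₀-categorical, $\operatorname{Aut}(M[N])=\Gamma$, and $M[N]$ interprets $N$.

3) $\pi:\Gamma\to\operatorname{Aut}(N)$ is a continuous open surjection. For finite closed $A$ we have $\pi(\Gamma_A)=\operatorname{Aut}(N)_{\ell(A)}$.

*Proof.* 1) Properties (i) and (ii) still hold if $\ell$ is replaced by $h\circ\ell$. Use back and forth between the two labelled hypergraphs.

2) A permutation in the closure of $\Gamma$ preserves edges and non-edges. It induces a permutation of the labels, which agrees on each finite set with an automorphism of $N$. Hence $\Gamma$ is closed.

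By (1), the orbit of a $k$-tuple is determined by the unlabelled hypergraph on its closure, the position of the tuple in it, and the $\operatorname{Aut}(N)$-orbit of the tuple of labels. The closure has bounded size, so there are finitely many possibilities.

Finally, $S_n$ is interpreted as the set of edges of size $n+1$ modulo equality of labels. The relations of $N$ pull back to $\Gamma$-invariant relations, which are therefore definable.

3) Continuity is clear. For the rest, apply (1) to $\mathrm{id}_A$, noting that $\emptyset$ is closed. $\square_{2.6}$

**2.7 Claim.** For finite closed $A$, the group $K=\Gamma_A\cap\ker\pi$ is f-connected.

*Proof.* Let $U\le K$ be open of finite index. We may assume that $U$ is normal. It contains $K_B$ for some finite closed $B\supseteq A$.

Let $\bar b$ enumerate $B$, and call the tuples $k\bar b$, for $k\in K$, *copies*. Two copies are *free* if their union is closed and is a free amalgam over $A$. Then:

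$(*)_1$ $K$ is transitive on ordered free pairs of copies;

$(*)_2$ given finitely many copies, some copy is free from each of them.

[Why? The first is 2.6(1). For the second, let $C$ be the closure of the given copies. Amalgamate $B$ freely with $C$ over $A$, embed the result over $C$ by (ii), and use $\boxdot$ and 2.6(1).]

By $(*)_2$ there is an infinite sequence of pairwise free copies $k_i\bar b$. Two of the $k_i$ lie in one coset of $U$. So some element of $U$ takes the first member of some free pair to the second. By $(*)_1$ and normality, this holds for every free pair.

Given $k\in K$, choose a copy free from both $\bar b$ and $k\bar b$. Passing through it, we obtain $u\in U$ with $u\bar b=k\bar b$. Then $k\in uK_B\subseteq U$. $\square_{2.7}$

**2.8 Conclusion.** If $\operatorname{Aut}(N)$ is f-connected, so is $\Gamma$. If $\operatorname{Aut}(N)$ is locally f-connected, so is $\Gamma$.

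*Proof.* The first assertion follows from 0.4(1) and 2.7 with $A=\emptyset$.

For the second, let $A$ be finite and closed. Choose an f-connected open subgroup $W\le\operatorname{Aut}(N)_{\ell(A)}$. The open subgroup $\Gamma_A\cap\pi^{-1}(W)$ maps onto $W$ by 2.6(3), with f-connected kernel by 2.7. Apply 0.4(1). $\square_{2.8}$

## §3 Preserving stability and dependence

**3.1 Context.** $\mathfrak C$ is a monster model of $\operatorname{Th}(M[N])$. It is a hypergraph with labels in a model of $\operatorname{Th}(N)$.

Every finite tuple of $\mathfrak C$ has the type of a tuple of $M$. So finite sets have finite closures, contained in their algebraic closures. The closure of an infinite set is the union of the closures of its finite subsets. We also have:

$\boxplus$ a bijection between closed subsets of $\mathfrak C$ is elementary if it preserves edges and non-edges and induces a partial elementary map, in the sense of $\operatorname{Th}(N)$, on the labels.

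[Why? Restrict to a finite closed subset, realize the two types in $M$, and apply 2.6(1). By 2.1, finite tuples of $N$ with the same type are conjugate under $\operatorname{Aut}(N)$.]

**3.2 Claim.** Let $C\subseteq\mathfrak C$ be closed and let $\bar b$ be a finite tuple. There is a countable closed $B\supseteq\bar b$ such that $B\cup C$ is closed and is a free amalgam over $B\cap C$.

*Proof.* For finite closed $A\subseteq C$ put $\rho(A)=\delta(\operatorname{cl}(A\bar b))-\delta(A)\ge0$. If $A\subseteq A'$, submodularity and the closedness of $A$ give
$$\delta(\operatorname{cl}(A'\bar b))\le\delta(\operatorname{cl}(A\bar b)\cup A')\le\delta(\operatorname{cl}(A\bar b))+\delta(A')-\delta(A).$$
So $\rho(A')\le\rho(A)$.

Let $\rho_*=\inf_A\rho(A)$. Choose increasing $A_k$ with $\rho(A_k)\to\rho_*$, and put $B_k=\operatorname{cl}(A_k\bar b)$. Replacing $A_k$ by $B_k\cap C$, we may assume $A_k=B_k\cap C$. Let $B=\bigcup_kB_k$.

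Suppose $A_k\subseteq A\subseteq C$ with $A$ finite and closed. Let $r$ be the number of edges of $A\cup B_k$ lying in neither $A$ nor $B_k$. Then
$$\delta(A\cup B_k)-\delta(A)=\rho(A_k)-\alpha r.$$
On the other hand, $\delta(W)-\delta(A)\ge\rho(A)\ge\rho_*$ for every finite $W\supseteq A\cup B_k$.

Suppose some edge of $B\cup C$ lies in neither $B$ nor $C$. For every large $k$ we can choose $A$ so that $r\ge1$. Then $\rho_*\le\rho(A_k)-\alpha$ for every large $k$, which is impossible.

Suppose $B\cup C$ is not closed. Then there are a finite $W_0\subseteq B\cup C$ and a finite $F$ disjoint from $B\cup C$ such that $\delta(W_0\cup F)=\delta(W_0)-\eta$, with $\eta>0$. For every large $k$ we can choose $A$ with $W_0\subseteq A\cup B_k$. By submodularity, $\delta(A\cup B_k\cup F)\le\delta(A\cup B_k)-\eta$. So $\rho_*\le\rho(A_k)-\eta$ for every large $k$, which is again impossible. $\square_{3.2}$

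**3.3 Claim.**

1) If $N$ is stable, so is $M[N]$.

2) If $N$ is dependent, so is $M[N]$.

*Proof.* 1) Let $C\prec\mathfrak C$ have cardinality $\lambda=\lambda^{\aleph_0}$. For a finite tuple $\bar b$, take $B$ as in 3.2. By $\boxplus$, the type $\operatorname{tp}(\bar b/C)$ is determined by:

(a) the countable set $B\cap C$;

(b) the unlabelled hypergraph on an enumeration of $B$, with $\bar b$ and the elements of $B\cap C$ marked;

(c) the type over $\ell(C)$, in $\operatorname{Th}(N)$, of the countable tuple of labels of $B$.

There are at most $\lambda^{\aleph_0}=\lambda$ possibilities.

2) Suppose not. Then there are an indiscernible sequence $\langle\bar a_i:i<\omega_1\rangle$, a finite tuple $\bar b$ and a formula $\varphi$ such that $\varphi(\bar a_i,\bar b)$ holds exactly for even $i$.

Let $C$ be the closure of the whole sequence. Take $B$ as in 3.2 and put $C_*=B\cap C$. As $C_*$ is countable, it is algebraic over $\{\bar a_i:i<\gamma\}$ for some $\gamma<\omega_1$. So $\langle\bar a_i:\gamma\le i<\omega_1\rangle$ is indiscernible over $C_*$.

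Let $\bar c_\gamma$ enumerate $\operatorname{cl}(C_*\bar a_\gamma)$, beginning with $\bar a_\gamma$. By Ramsey's theorem, compactness and an automorphism over $C_*$, we can extend the $\bar a_i$, for $i\ge\gamma$, to a $C_*$-indiscernible sequence $\langle\bar e_i\rangle$ of realizations of $\operatorname{tp}(\bar c_\gamma/C_*)$. Then $\bar e_i$ enumerates $C_i=\operatorname{cl}(C_*\bar a_i)\subseteq C$.

Each $B\cup C_i$ is a free amalgam over $C_*$. It is closed in $B\cup C$ by $\boxdot$, and hence in $\mathfrak C$.

The countable tuples of labels of the $\bar e_i$ form an indiscernible sequence in $\operatorname{Th}(N)$. As $N$ is dependent, each formula over the countable set $\ell(B)$ has an eventually constant truth value on this sequence. There are only countably many such formulas. So the type of these tuples over $\ell(B)$ is eventually constant.

For large $i$, then, $\boxplus$ applies to the map $B\cup C_i\to B\cup C_{i+1}$ which fixes $B$ and sends $\bar e_i$ to $\bar e_{i+1}$. Thus $\bar a_i$ and $\bar a_{i+1}$ have the same type over $\bar b$, a contradiction. $\square_{3.3}$

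## §4 The examples

**4.1 Proof of Theorem 0.1.** Let $N$ have the structures $Y_1,Y_2,\dots$ as its sorts, with no relations between different sorts. It satisfies 2.1, and $\operatorname{Aut}(N)=P$. It is dependent, since each formula is a Boolean combination of formulas of the separate sorts.

By 2.6 and 3.3, $M[N]$ is ℵ₀-categorical and dependent. By 1.7(a) and 2.8, its automorphism group is f-connected and locally f-connected. So $M[N]$ is G-finite by 0.4(3).

Its automorphism group maps onto $P/P^2$, which has $2^{2^{\aleph_0}}$ hyperplanes by 1.7(c). Their preimages are the required subgroups of index 2. $\square_{0.1}$

**4.2 Proof of Theorem 0.2.** We construct a double cover which splits abstractly but not topologically.

Let $N'$ have sorts $S_n=(Y_1\times\dots\times Y_n)/\langle z\rangle$, with a predicate for each $P$-orbit of finite tuples. It is interpretable in the structure $N$ of 4.1, so it is dependent and satisfies 2.1.

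$(*)_1$ The natural map $\theta:P\to\operatorname{Aut}(N')$ is a continuous open surjection with kernel $\langle z\rangle$.

[Why? An element $h$ of the kernel sends each $(y_1,\dots,y_n)$ to itself or to its translate by $z$. Fix $y_1$, and multiply $h$ by $z$ if necessary so that $hy_1=y_1$. As $z_1$ has no fixed points, $h$ is the identity on every $Y_n$ with $n\ge2$. As $z_2$ has no fixed points, $h$ is then the identity on $Y_1$ too.

The image of $\theta$ is dense, by the choice of predicates. Suppose $\theta(h_k)\to g$. For each $y\in Y_n$, the sequences $h_k(y)$ and $h_k^{-1}(y)$ eventually take at most two values each. So a subsequence of the $h_k$ converges in $P$, and its limit maps to $g$.]

Let $M'=M[N']$ and $\Gamma'=\operatorname{Aut}(M')$, with the map $\pi':\Gamma'\to\operatorname{Aut}(N')$ of 2.5. By $(*)_1$, 1.7(a) and 2.8, the group $\Gamma'$ is locally f-connected. Put
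$$\widehat\Gamma=\{(g,h)\in\Gamma'\times P:\pi'(g)=\theta(h)\},\qquad \hat z=(1,z).$$
This is a Polish group, and $\hat z$ is a central involution in it.

$(*)_2$ $\widehat\Gamma$ is f-connected and locally f-connected.

[Why? The projection onto $P$ has kernel isomorphic to $\ker\pi'$, so 2.7 and 0.4(1) give the first assertion. The projection onto $\Gamma'$ has kernel $\langle\hat z\rangle$. It therefore restricts to a topological isomorphism between open subgroups, which gives the second.]

The group $\widehat\Gamma$ acts faithfully on $M'\sqcup Y_1$, through $g$ on the first part and through $h$ on the second. Let $M_1$ be this set, with a predicate for each orbit of finite tuples.

$(*)_3$ $M_1$ is ℵ₀-categorical and dependent, and $\operatorname{Aut}(M_1)=\widehat\Gamma$ as topological groups.

[Why? The sort $S_1$ is $X_1$, so $X_1$ is interpreted in $M'$. Fix $a\in Y_1$. The stabilizer $\widehat\Gamma_a$ projects isomorphically onto the stabilizer of the imaginary $pa$ in $\Gamma'$. By $\boxtimes$, its action on $Y_1$ is identified with its action on $X_1\times\mathbb F_2$, trivial on the second factor.

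Hence $(M_1,a)$ is interpretable in $(M',pa)$, which gives ℵ₀-categoricity and dependence. It also follows that $\widehat\Gamma_a$ is a closed permutation group, so it equals $\operatorname{Aut}(M_1)_a$. Any automorphism of $M_1$ can be composed with an element of $\widehat\Gamma$ so as to fix $a$. So the continuous injection $\widehat\Gamma\to\operatorname{Aut}(M_1)$ is onto, and is therefore a homeomorphism.]

Let $M_2$ be the disjoint union of $M'$ and a two-element set named by a predicate. It is ℵ₀-categorical and dependent, and $\operatorname{Aut}(M_2)=\Gamma'\times\mathbb Z/2$. Both $M_1$ and $M_2$ are G-finite by 0.4(3).

By 1.7(b) there is a homomorphism $P\to\mathbb Z/2$ which is non-trivial on $z$. Composing it with the projection gives $\chi:\widehat\Gamma\to\mathbb Z/2$, non-trivial on $\hat z$. Hence, as abstract groups,
$$\operatorname{Aut}(M_1)=\ker\chi\times\langle\hat z\rangle\cong\Gamma'\times\mathbb Z/2=\operatorname{Aut}(M_2).$$
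But $\operatorname{Aut}(M_2)$ has an open subgroup of index 2, and by $(*)_2$ the group $\operatorname{Aut}(M_1)$ has none. $\square_{0.2}$

**4.3 Conclusion.** Let $Q$ be a metrizable profinite group. There is a countable, one-sorted, stable, ℵ₀-categorical structure whose automorphism group maps continuously onto $Q$ with f-connected kernel. In particular, some stable ℵ₀-categorical structure fails the small index property.

*Proof.* Choose decreasing open normal subgroups $Q_n$ with trivial intersection. Let $N$ have the finite sorts $Q/Q_n$, with all $Q$-invariant relations. Then $N$ is stable and $\operatorname{Aut}(N)=Q$. Apply 2.6, 2.7 and 3.3(1).

For the last assertion take $Q=(\mathbb Z/2)^\omega$. The limit along a non-principal ultrafilter is a homomorphism onto $\mathbb Z/2$ whose kernel is not open. The preimage of this kernel is not open either, since $\pi$ is an open map. $\square_{4.3}$

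**4.4 Discussion.** The structure of 4.1 is not G-compact, so it is also a dependent example of the phenomenon in [Iv10].

To see this, suppose $a,b\in Y_n$ begin an indiscernible sequence. Equation $(\circledast)$ for its first three terms gives $d(a,b)\in D$. So points at Lascar distance at most $k$ satisfy $\|d(a,b)\|\le2k-1$. Choosing $a_n\in Y_n$, we see that the sequences $(a_n)_n$ and $(z_na_n)_n$ have different Lascar strong types.

On the other hand, their corresponding finite subtuples have the same Lascar strong type. Indeed, by ℵ₀-categoricity a bounded invariant equivalence relation on a type of finite tuples is definable and has finitely many classes. By f-connectedness it has only one class. Hence equality of Lascar strong types of $\omega$-tuples is not type-definable.

**4.5 Question.** Does an ℵ₀-categorical G-finite structure have the small index property if it is also G-compact over every finite set? Does it if it is stable?
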